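# The speed of the stochastic Fisher–KPP front: the Brunet–Derrida–Mueller–Munier formula and its next term

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Fisher–KPP equation with Wright–Fisher noise of variance $1/N$. Brunet, Derrida, Mueller and Munier conjectured in 2006 that its front speed is $2-\pi^2/\log^2N+(6\pi^2+o(1))\log\log N/\log^3N$. We prove this and determine the next term, of order $1/\log^3N$. We also prove that, on the time scale $\log^3N$, the front position converges to a Lévy process with the cumulants they predicted.

## 1. Introduction

Let $\dot W$ be space-time white noise, and consider
$$\partial_tu=\partial_x^2u+u(1-u)+\sqrt{u(1-u)/N}\;\dot W. \tag{1}$$
Let $\mathcal C$ be the set of continuous $u:\mathbb R\to[0,1]$ for which $l(u)=\inf\{x:u(x)<1\}$ and $r(u)=\sup\{x:u(x)>0\}$ are finite. We use three known facts.

- For $u_0\in\mathcal C$, equation (1) has a solution, unique in law, which stays in $\mathcal C$ [13, Theorem 1.1]. In particular it is a Markov process.
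- For large $N$, $r(u_t)/t$ converges almost surely to a constant $v_N$, and $r(u_t)-l(u_t)$ converges in law [14].
- Up to translation, $U''+2U'+U(1-U)=0$ has a unique solution decreasing from $1$ to $0$. Classically, $e^xU(x)=ax+b+o(1)$ as $x\to\infty$, with $a>0$.

We fix the translate of $U$ with $b=0$, and define $\alpha>0$ by
$$e^xU(x)=\alpha x+o(1).$$
Throughout, $L=\log N$ and $\gamma_E$ is Euler's constant.

### Previous results

Brunet and Derrida [4] predicted that $2-v_N\sim\pi^2/L^2$. Brunet, Derrida, Mueller and Munier [5] refined this to
$$\frac{L^3}{\log L}\Big(v_N-2+\frac{\pi^2}{L^2}\Big)\longrightarrow6\pi^2. \tag{2}$$
They also predicted that the $n$-th cumulant of the front position, $n\ge2$, grows at rate $2\pi^2n!\,\zeta(n)/L^3$. Their theory does not determine the $L^{-3}$ term of the speed, which they fitted numerically in a lattice model.

After a lower bound by Conlon and Doering [6], Mueller, Mytnik and Quastel proved the Brunet–Derrida prediction. Their bounds [12, Theorem 1.1 of the arXiv version] place the limit points of the left side of (2) in $[-24\pi^2,8\pi^2]$. To our knowledge this is the best previous result.

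For branching random walks with selection, Bérard and Gouéré [2] obtained the $L^{-2}$ correction. For $N$-particle branching Brownian motion with specially prepared initial data, Maillard [11] proved a Lévy limit on the time scale $L^3$, with the predicted centring. As he notes, this does not determine the asymptotic speed. For equations with Wright–Fisher noise, Etheridge, Forien, Hughes and Penington [7] proved a fluctuation theorem for fully pushed fronts, a class that excludes (1).

### New results

**Theorem 1.** As $N\to\infty$,
$$v_N=2-\frac{\pi^2}{L^2}+\frac{2\pi^2}{L^3}\Big(3\log L+\gamma_E+2\log\frac\alpha\pi\Big)+O\Big(\frac{(\log L)^{12}}{L^4}\Big).$$
In particular, conjecture (2) holds.

Define the position of a front by $X(u)=2\log\big(\int e^{x/2}u\,dx\big/\int e^{x/2}U\,dx\big)$, and put $X_t=X(u_t)$. With $\psi=\Gamma'/\Gamma$, let $\mathcal X$ be the Lévy process satisfying
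$$\log Ee^{i\theta\mathcal X_1}=-2\pi^2i\theta\big(\psi(1-i\theta)+\gamma_E\big)=2\pi^2\int_0^\infty(e^{i\theta x}-1-i\theta x)\frac{e^x\,dx}{(e^x-1)^2}.$$
The $n$-th cumulant of $\mathcal X_1$ is $2\pi^2n!\,\zeta(n)$ for $n\ge2$.

**Theorem 2.** Let $u_0\in\mathcal C$ be fixed, or let $u_0$ have a law on $\mathcal C$ that is stationary for the solution seen from $r(u_t)$. As $N\to\infty$:

(a) For $s>0$ and $t=sL^3$, $\int e^{x/2}|u_t(X_t+x)-U(x)|\,dx\to0$ in probability.

(b) For $0<s_0<\dots<s_j$, the increments of $s\mapsto X_{sL^3}-v_NsL^3$ between these times converge jointly in law to those of $\mathcal X$.

Theorem 1 takes $t\to\infty$ first. Theorem 2 concerns times of order $L^3$; we do not compute the variance or higher cumulants as $t\to\infty$ at fixed $N$.

### Method and credit

Ferré and Stoltz [8] estimate the principal eigenvalue of a discretized Feynman–Kac semigroup by constructing an approximate eigenfunction and integrating its residual against the unknown stationary law. This requires no quantitative mixing estimate.

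We apply that idea to the generator of (1). We construct approximate eigenfunctions on which translations act by $e^{i\theta y}$. Their eigenvalues give the Lévy exponent, and their derivative at $\theta=0$ gives the speed. The residuals are bounded on the whole state space, so crude control of atypical states suffices.

Several ingredients have precedents. The truncated wave appears in [12], and the sine weight in [4, 3]. Hallatschek [9] paired a noisy wave with a fixation probability to cancel the noise. The exponential pairing is the self-duality function of [1]. The Gumbel variable is analogous to that of [10]. Removing the reaction term locally by Girsanov's theorem is used in [13].

## 2. Conventions and a profile

Put
$$k=\pi/L,\qquad\gamma=\sqrt{1-k^2},\qquad c=2\gamma,\qquad\kappa=2\pi^2/L^3,\qquad\ell=(\log L)^2.$$
Then $c=2-\pi^2/L^2+O(L^{-4})$ and $Ne^{-\gamma L}=1+O(1/L)$.

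We take $N$ large. Constants $C$ are independent of $N$ and of the initial state. A quantity is *negligible* if it is $O(L^{-j})$ for every $j$; an example is $L^Ce^{-\ell/C}$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. We write $\langle f,g\rangle=\int fg\,dx$.

**From now on we work in the frame moving at speed $c$.** Then $w=e^{\gamma x}u$ satisfies
$$\partial_tw=w''+k^2w-uw+\dot M,\qquad \dot M=\sqrt{e^{\gamma x}w(1-u)/N}\;\dot W. \tag{3}$$
Let $A(u)=\int w\,dx$ and $A_t=A(u_t)$.

We use (3) in weak and mild form. Bounded test functions are allowed, since $w\le e^{\gamma x}$ and $Eu_t$ has a Gaussian right tail. Piecewise smooth ones are justified by mollification. A nonnegative test function with a Dirichlet condition, extended by zero, has a convex kink. This contributes a nonnegative term because $w\ge0$.

**Lemma 3.** There are $\alpha_N=\alpha+O(L^{-2})$ and a $C^1$ function $V$, strictly decreasing from $1$ to $0$, with the following properties.

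(i) $V''+cV'+V(1-V)=0$ on $(-\infty,L-2)$, and $\Psi=e^{\gamma x}V$ satisfies
$$\Psi(x)=\alpha_Nk^{-1}\sin(kx)\mathbf 1_{[0,L]}(x)+O\big(e^{-|x|/2}+e^{-|x-L|/2}\big). \tag{4}$$
This estimate may be differentiated on $[L/3,2L/3]$.

(ii) Put $Q(x)=V(L-x)$ and $\rho=Q''-cQ'+Q(1-Q)$. Then
$$0\le\rho\le Q',\qquad \rho\le2Q\mathbf 1_{x\le2},\qquad Q(1-Q)\le3Q'.$$

*Proof.* Let $U_N$ solve $U_N''+cU_N'+U_N(1-U_N)=0$ along the decreasing branch of the unstable manifold of $(1,0)$, with $U_N(0)=U(0)$. Smooth dependence on $c$ gives $U_N=U+O(k^2)$ in $C^1$ on compact sets. The function $h=e^{\gamma x}U_N$ solves
$$h''+k^2h=g,\qquad g=e^{-\gamma x}h^2.$$

The energy $H=(h'^2+k^2h^2)^{1/2}$ satisfies $|H'|\le g$. Fix a large $x_0$, so that $H(x_0)\le3\alpha/2$ and $|h(x_0)|\le2\alpha x_0$. As long as $H\le2\alpha$ we have $|h|\le2\alpha x$, so $H$ can increase by less than $\alpha/2$. Hence $|h|\le C(1+x)$ on $[0,\infty)$.

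The difference $d=h-e^xU$ satisfies $|d''|\le C(1+x)(k^2+e^{-\gamma x}|d|)$. Gronwall's lemma gives $|d|\le Ck^2(1+x)^3$. Variation of constants gives
$$h(x)=a\frac{\sin kx}k+b\cos kx+\int_x^\infty\frac{\sin k(z-x)}k\,g(z)\,dz,$$
where, by comparison with the case $k=0$,
$$a=h'(0)+\int_0^\infty g\cos kz\,dz=\alpha+O(k^2),\qquad b=h(0)-\int_0^\infty g\,\frac{\sin kz}k\,dz=O(k^2).$$
The integral over $[x,\infty)$ and its derivative are $O(e^{-x/2})$. Translate $U_N$ by $O(k^2)$ to remove $b$, and call the resulting amplitude $\alpha_N$.

Thus $U_N>0$ on $(-\infty,L-\frac12]$. It decreases there, since $(e^{cx}U_N')'<0$. For $s\in[\frac12,2]$ we have $-U_N'/U_N=1+1/s+o(1)$ at $L-s$. Choose $x_*\in[L-2,L-\frac12]$ where this ratio equals $2$. Let $V=U_N$ up to $x_*$, and $V(x)=U_N(x_*)e^{-2(x-x_*)}$ afterwards. This proves (i).

On the exponential piece, $Q'=2Q$ and $\rho=(5-2c-Q)Q$, which gives (ii). On the other piece $\rho=0$, and $\phi=V(1-V)+3V'$ satisfies
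$$\phi'\le-3\phi+(3c-8)|V'|\le-3\phi.$$
Since $e^{3x}\phi\to0$ at $-\infty$, we get $\phi\le0$. ∎

Write $NQ(x)=e^{\gamma x}q(x)$, so that $q(x)=Ne^{-\gamma L}\Psi(L-x)$. Lemma 3 gives
$$q\le C\min(1+x_+,L),\qquad q\ge L/C\ \text{ on }[L/3,2L/3],\qquad N\rho\le Ce^{\gamma x}\mathbf 1_{x\le2}. \tag{5}$$

## 3. Approximate eigenfunctions

Let $Q_y=Q(\cdot-y)$, and define $\rho_y$ and $q_y$ in the same way. Set
$$Z_y(u)=2N\langle u,Q_y\rangle,\qquad R_y(u)=2N\big[\langle u,\rho_y\rangle-\langle u^2,Q_y(1-Q_y)\rangle\big].$$
For $u\in\mathcal C$, the map $y\mapsto e^{-Z_y(u)}$ is a distribution function with exponential tails. Lemma 3(ii) gives
$$e^{-Z_y}|R_y|\le3\,\partial_ye^{-Z_y}. \tag{6}$$
For $f\in C^1$ with bounded derivative, define
$$F_f(u)=\int f(y)\,\partial_ye^{-Z_y(u)}\,dy,\qquad B_f(u)=\int f'(y)\,e^{-Z_y(u)}R_y(u)\,dy.$$
Then $|B_f|\le3\|f'\|_\infty$ on all of $\mathcal C$. When $f(y)=y$ we write $F$ and $B$.

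**Lemma 4.** For $u_0\in\mathcal C$ and every bounded stopping time $\sigma$,
$$EF_f(u_\sigma)=F_f(u_0)+E\int_0^\sigma B_f(u_s)\,ds. \tag{7}$$
Moreover $EF(u_t)/t\to v_N-c$.

*Proof.* By Itô's formula, the drift of $e^{-Z_y(u_t)}$ is
$$-2Ne^{-Z_y}\big[\langle u,Q_y''-cQ_y'\rangle+\langle u(1-u),Q_y-Q_y^2\rangle\big]=-e^{-Z_y}R_y.$$
Take expectations, multiply by $-f'(y)$ and integrate in $y$. This gives (7), with Fubini's theorem justified by (6).

Let $Y_t$ have conditional distribution function $e^{-Z_y(u_t)}$ given $u_t$, and let $H_t(y)=P(Y_t\le y)$. By (6), $|\partial_tH|\le3\partial_yH$. Hence $H_0(y-3t)\le H_t(y)\le H_0(y+3t)$, and $(Y_t/t)_{t\ge1}$ is uniformly integrable.

Since $Z_y$ is increasing in $u$, we can couple so that $l(u_t)+Y'\le Y_t\le r(u_t)+Y'$, where $Y'$ has distribution function $\exp(-Z_y(\mathbf 1_{(-\infty,0]}))$. Therefore $Y_t/t\to v_N-c$ in probability, and so in mean. ∎

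We next evaluate $Z_y$ and $R_y$ on the profile. Put
$$y_*=\log(\alpha^2L^3/\pi^2),\qquad z_y=e^{y_*-y},\qquad\nu(dy)=z_ye^{-z_y}\,dy.$$
The measure $\nu$ is a Gumbel law with mean $y_*+\gamma_E$.

**Lemma 5.** Uniformly for $|y|\le\ell$,
$$Z_y(V)=z_y\big(1+O(\ell/L)\big),\qquad R_y(V)=\kappa z_y\big(y+O(\ell/L)\big).$$

*Proof.* By (4),
$$Z_y(V)=2e^{-\gamma y}\langle\Psi,q_y\rangle=e^{-\gamma y}\alpha_N^2k^{-2}L\big(1+O(\ell/L)\big),$$
which is the first claim.

The region $x>L/2$ contributes $O(e^{-L/5})$ to $R_y(V)$. For $x<L/2$, the equations for $V$ and $Q$ give
$$V\rho_y-V^2Q_y(1-Q_y)=(VQ_y'-V'Q_y-cVQ_y)'-V(1-V)Q_y^2.$$
The last term also contributes $O(e^{-L/5})$. Up to errors of this size,
$$R_y(V)=2e^{-\gamma y}(\Psi q_y'-\Psi'q_y)(L/2)=2e^{-\gamma y}Ne^{-\gamma L}\alpha_N^2\,\frac{\sin ky}k.$$
Since $\kappa z_y=2\alpha^2e^{-y}$, the second claim follows. ∎

## 4. Local equilibrium

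To *normalise* $u$ means to translate it so that $A(u)=1$. Let $\mathcal G$ be the set of $u\in\mathcal C$ whose normalisation satisfies
$$\int_{L/3}^{2L/3}w\,dx\ge e^{-\ell}.$$
With $J=[2L/5,3L/5]$, we have the sufficient condition
$$|\log A(u)|\le3\ell\quad\text{and}\quad\int_Jw\ge e^{-\ell}A(u)\quad\Longrightarrow\quad u\in\mathcal G. \tag{8}$$
Put $\tau=\ell L^2$, $n=\lceil\ell\rceil$, $T=(n+2)\tau$ and $\eta=\ell^2/L$.

**Proposition 6.** The following hold uniformly in $u_0\in\mathcal G$.

(a) For each $t\in[T-L^2,T]$, $u_t\in\mathcal G$ w.o.p.

(b) There is a random variable $m$ such that, whenever $|f'|\le1$,
$$E\Big|B_f(u_T)-\kappa\int yf'(m+y)\,\nu(dy)\Big|\le C\ell^6L^{-4}.$$
If also $|f|\le1$, then
$$E\Big|F_f(u_T)-\int f(m+y)\,\nu(dy)\Big|\le C\ell^5L^{-1}.$$

(c) $\int e^{x/2}|u_T(m+x)-U(x)|\,dx\to0$ in probability.

We will bound $w$ from below w.o.p., and from above in mean, by two nearly equal linear evolutions. This needs two lemmas.

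**Lemma 7.** Let $A_0=1$, and allow the reaction term $u(1-u)$ to be multiplied by any predictable factor in $[0,1]$. Then $e^{-k^2t}A_t$ is a supermartingale. For $0<t\le T$ and $t'=(t-1)_+$,
$$Ew_t(x)\le C(t\wedge1)^{-1/2}EA_{t'},\qquad u_tw_t\le C(t\wedge1)^{-1/2}A_{t'}\,e^{-\gamma x}w_t+\Xi_t,$$
where $\Xi_t\ge0$ and $E\|\Xi_t\|_1\le N^{-1/2}$.

*Proof.* We have $\partial_tw\le w''+k^2w+\dot M$, which gives the first assertion. The mild formula on $[t',t]$ gives $w_t\le h+\xi$, where $h=C(t\wedge1)^{-1/2}A_{t'}$ and $\xi$ is a centred stochastic convolution. This bounds $Ew_t$ and implies $w_t^2\le2hw_t+\xi^2$.

Take $\Xi_t=e^{-\gamma x}\xi^2$. With $p$ the heat kernel, Itô's isometry gives
$$E\|\Xi_t\|_1\le\frac CN\int_{t'}^t\Big(\int e^{-\gamma x}p_{t-s}(x)^2dx\Big)EA_s\,ds\le\frac{Ce^{k^2T}}N\le N^{-1/2}.\qquad∎$$

Let $I^-=[10\ell,L-10\ell]$ and $I^+=[-10\ell,L+10\ell]$. Let $\mathsf P^-$ be the semigroup of $\partial_x^2+k^2$ on $I^-$ with Dirichlet conditions. Let $\mathsf P^+$ be the semigroup of $\partial_x^2+k^2-\mathbf 1_{\mathbb R\setminus I^+}$ on $\mathbb R$. Their kernels satisfy $p^-\le p^+$. Put
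$$\varphi(x)=\sin\big(\pi(x-10\ell)/|I^-|\big)\mathbf 1_{I^-}(x).$$

**Lemma 8.** For $t\le T$, $p_t^\pm\le C(t\wedge1)^{-1/2}$ and $\int p_t^\pm(z,x)\,dx\le C$. For $\tau\le t\le2\tau$, uniformly in $z$ and $x$,
$$p_t^-(z,x)=\frac2L\varphi(z)\varphi(x)\big(1+O(\eta)\big),\qquad\int p_t^+(z,x)\,dx=\frac4\pi\varphi(z)+O(\eta).$$

*Proof.* The formula for $p^-$ follows from its sine series and the inequality $|\sin j\theta|\le j|\sin\theta|$. For $t\le L^2$, the bounds follow from $p_t^+\le e^{k^2t}p_t$.

The eigenvalues below $1$ of the square well $-\partial_x^2+\mathbf 1_{\mathbb R\setminus I^+}$ are $k_j^2$, where $k_j|I^+|+2\arcsin k_j=j\pi$. Thus $k_1^2=k^2+O(\ell/L^3)$ and $k_2^2\ge3k^2$. The ground state is a cosine in $I^+$ with exponential tails. Normalised in $L^2(\mathbb R)$, it equals $\varphi_1=\sqrt{2/L}\,(\varphi+O(\ell/L))$.

Since $\|p^+_{L^2/2}(z,\cdot)\|_2^2\le C/L$, the spectral theorem gives, for $t\ge L^2$,
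$$p_t^+(z,x)=e^{(k^2-k_1^2)t}\varphi_1(z)\varphi_1(x)+O(L^{-1}e^{-2k^2t}).$$
A Brownian path ending outside $[-L,2L]$ either spends its last $L$ time units outside $I^+$, or travels a distance $L/2$ during them. By the Feynman–Kac formula, such endpoints have total mass at most $e^{k^2T-L/C}$. Integrating the last display over $[-L,2L]$ finishes the proof. ∎

### Proof of Proposition 6

Normalise $u_0$, and put $S_t=\langle w_t,\varphi\rangle$. Then $S_0\ge e^{-\ell}/2$.

**Step 1: an upper bound in mean.** Let $\tilde P$ be the law up to time $T$ obtained by switching off the reaction term on $x>L+10\ell$ through Girsanov's theorem. Its relative entropy with respect to $P$ is
$$\frac N2\tilde E\int_0^T\!\!\int_{L+10\ell}^\infty u(1-u)\,dx\,dt\le Ce^{-10\gamma\ell}\int_0^T\tilde EA_t\,dt. \tag{9}$$
By Lemma 7, the same bound applied to the stopped densities shows that they are uniformly integrable. So the change of measure is legitimate.

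Since $(1-u)w\le e^{\gamma x}$, under $\tilde P$ we have
$$\partial_tw\le w''+k^2w-\mathbf 1_{\mathbb R\setminus I^+}w+e^{\gamma x}\mathbf 1_{x<-10\ell}+\dot M.$$
Lemma 8 gives $\tilde EA_t\le C$ for $t\le T$. It also gives, for $\tau\le t-s\le2\tau$,
$$\tilde E[A_t\mid\mathcal F_s]\le\frac4\pi S_s+C\eta A_s+e^{-9\ell}. \tag{10}$$

By (9) and Pinsker's inequality, $P$ and $\tilde P$ are at negligible total variation distance. The quantities inside the expectations in (b) are bounded. It therefore suffices to prove the proposition under $\tilde P$.

The supermartingale maximal inequality, applied on successive intervals of length $L^2$, gives
$$\sup_{t\le T}A_t\le e^\ell\quad\text{w.o.p.} \tag{11}$$

**Step 2: a lower bound.** For fixed $s<t\le T$, put $\mathcal E_{s,t}=\|(\mathsf P^-_{t-s}w_s-w_t)_+\|_1$. We claim that
$$\mathcal E_{s,t}\le e^{-3\ell}\quad\text{w.o.p.} \tag{12}$$
On $I^-$ we have
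$$w_t\ge\mathsf P^-_{t-s}w_s-\int_s^t\mathsf P^-_{t-r}(u_rw_r)\,dr+\int_s^t\!\!\int p^-_{t-r}(z,\cdot)\,M(dr,dz).$$
By Lemma 7, on the event (11) the middle term has $L^1$ norm at most
$$CTe^{2\ell-10\gamma\ell}+C\int_0^T\|\Xi_r\|_1\,dr.$$
By Lemmas 7 and 8, the variance of the last term at each point $x$ is at most
$$N^{-1}e^{\gamma(L-10\ell)}\int_s^t\!\!\int p^-_{t-r}(z,x)^2\,\tilde Ew_r(z)\,dz\,dr\le CTe^{-10\gamma\ell}.$$
So the expectation of $\mathcal E_{s,t}$ on the event (11) is at most $e^{-4\ell}$. Markov's inequality proves (12).

**Step 3: the bulk.** Let $G_j$ be the event that $S_{(i+1)\tau}\ge S_{i\tau}/2$ for all $i<j$. On $G_j$, for $j\le n$, we have $S_{j\tau}\ge e^{-2\ell}$. Moreover
$$S_{(j+1)\tau}\ge(1-C\eta)S_{j\tau}-\mathcal E_{j\tau,(j+1)\tau}.$$
Hence $G_n$ holds w.o.p., by (12).

Put $a_j=\tilde E[A_{j\tau}/S_{j\tau};G_j]$. By (10),
$$a_{j+1}\le2\tilde E[A_{(j+1)\tau}/S_{j\tau};G_j]\le3+C\eta a_j.$$
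As $a_0\le2e^\ell$ and $\eta\to0$, it follows that $a_n\le C$.

Let $G=G_n\cap\{A_{n\tau}\le e^\ell\}$ and $S=S_{n\tau}$. On $G$ define $m$ and $\mu$ by
$$\mu=e^{\gamma m}=\frac{2kS}{\alpha_NL},$$
and set $m=0$ elsewhere. On $G$ we have $|m|\le3\ell$ and $e^{-3\ell}\le\mu\le e^\ell$. Put
$$\bar u=V(\cdot-m),\qquad\bar w=e^{\gamma x}\bar u=\mu\Psi(\cdot-m),\qquad d_t=w_t-\bar w.$$

Fix $t\in[T-\tau,T]$, and let $v=\mathsf P^-_{t-n\tau}w_{n\tau}$. Lemma 8 gives $v=\frac2LS\varphi\,(1+O(\eta))$. By (4), $\|v-\bar w\|_1\le C\eta S$. Also,
$$\|w_t-v\|_1=A_t-\|v\|_1+2\mathcal E_{n\tau,t}.$$
On $G$, the ratio $\mathcal E_{n\tau,t}/S$ is always at most $2$, and it is at most $e^{-\ell}$ w.o.p. Using (10) and $a_n\le C$, we obtain $\tilde E[\|d_t\|_1/S;G]\le C\eta$. Equivalently,
$$\tilde E[\mu^{-1}\|d_t\|_1;G]\le C\ell^2L. \tag{13}$$

By (12), and by Markov's inequality applied to $\tilde E[A_t/S;G]\le C$,
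$$\int_Jw_t\ge S/4\quad\text{and}\quad A_t\le e^\ell S/4\quad\text{w.o.p.} \tag{14}$$
Together with (8) and (11), this proves (a).

**Step 4: the front.** For $x<L/3$ and $t\in[T-L^2,T]$,
$$\partial_td=d''+(k^2-u-\bar u)d+\dot M.$$
Let $\xi$ solve $\partial_t\xi=\xi''+\mathbf 1_{x\le L/3}\dot M$ with $\xi_{T-L^2}=0$. Then $\tilde E\xi_t(x)^2\le CLe^{-L/3}$.

On $x<L/3$, the difference $d-\xi$ solves a heat equation with continuous forcing and no noise. Since $0\le u+\bar u\le2$, Kato's inequality gives, pathwise and in distributions,
$$\partial_t|d-\xi|\le|d-\xi|''+k^2|d-\xi|+2|\xi|.$$
Consequently $\delta(t,x)=\tilde E[\mu^{-1}|d_t(x)-\xi_t(x)|;G]$ satisfies
$$\partial_t\delta\le\delta''+k^2\delta+e^{-L/7},\qquad\delta(t,-10\ell)\le e^{-6\ell},\qquad\int_{-10\ell}^{L/3}\delta(t,x)\,dx\le C\ell^2L.$$
The second bound uses $|d|\le e^{\gamma x}$, and the third is (13).

Fix $|x|<10\ell$. Let $p^0$ be the Dirichlet heat kernel of $(-10\ell,\infty)$. Let $\omega$ be a smooth cutoff equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac13,\infty)$. Test the differential inequality against
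$$\phi(t,z)=\omega(z/L)\,e^{k^2(T-t)}p^0_{T-t}(z,x).$$
Since $x$ is within $20\ell$ of the boundary, the reflection formula gives
$$\phi(T-L^2,\cdot)\le C\ell L^{-2},\qquad|(\partial_t+\partial_z^2+k^2)\phi|\le C\ell L^{-4}.$$
The boundary and source terms are negligible. Hence $\delta(T,x)\le C\ell^3/L$. Using $|d|\le e^{\gamma x}$ to the left of $-10\ell$, we conclude that
$$\tilde E\Big[\mu^{-1}\int_{-\infty}^{10\ell}|d_T|\,dx;\,G\Big]\le C\ell^4/L. \tag{15}$$

**Step 5: the functionals.** Define
$$\Delta=\frac\ell L+\frac{\|d_T\|_1}{\mu L^2}+\frac\ell\mu\int_{-\infty}^{10\ell}|d_T|\,dx.$$
By (13) and (15), $\tilde E[\Delta;G]\le C\ell^5/L$.

Let $\Omega\subset G$ be the event on which (14) holds at $t=T$ and
$$\int_{10\ell}^\infty(u_Tw_T+\bar u\bar w)\,dx\le e^{-7\ell}.$$
It holds w.o.p., by Lemma 7, (11) and (4). On $\Omega$, for $|y|\le\ell$, the bounds (5) give
$$Z_{m+y}(u_T)\ge C^{-1}L\mu^{-1}e^{-\gamma y}S,\qquad|Z_{m+y}(u_T)-Z_y(V)|\le CL\mu^{-1}e^{-\gamma y}\|d_T\|_1,$$
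$$|R_{m+y}(u_T)-R_y(V)|\le C\mu^{-1}e^{-\gamma y}\Big(\ell\int_{-\infty}^{10\ell}|d_T|\,dx+Le^{-7\ell}\Big).$$
Abbreviate $Z=Z_{m+y}(u_T)$ and $R=R_{m+y}(u_T)$. Lemma 5 turns these bounds into
$$Z\ge z_y/C,\qquad|Z-z_y|\le C\Delta z_y,\qquad|R-\kappa yz_y|\le C\kappa\Delta z_y.$$
Since $\int(z_y+z_y^2)e^{-z_y/C}dy$ is bounded,
$$\int_{-\ell}^\ell|e^{-Z}-e^{-z_y}|\,dy\le C\Delta,\qquad\int_{-\ell}^\ell|e^{-Z}R-\kappa yz_ye^{-z_y}|\,dy\le C\kappa\ell\Delta.$$

The law with distribution function $e^{-Z}$ has mass at most $(1+\Delta)e^{-\ell/2}$ outside $[-\ell,\ell]$. By (6), the contribution of that region to $B_f$ is at most three times this mass. The corresponding tails for $\nu$ are negligible. Taking expectations proves the first estimate in (b). Integration by parts on $[-\ell,\ell]$ gives the second.

Finally, for any fixed $b>0$,
$$\int e^{x/2}|u_T(m+x)-V(x)|\,dx\le2e^{-b/2}+\frac{e^b}\mu\int_{-\infty}^{10\ell}|d_T|\,dx+\frac{e^{-\ell/3}}\mu\|d_T\|_1.$$
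Also $\int e^{x/2}|V-U|\,dx\to0$ by dominated convergence. Now (c) follows from (13) and (15). ∎

## 5. The solution is usually in $\mathcal G$

Let $\mathcal H$ be the set of $u\in\mathcal C$ whose normalisation satisfies $\int_{L+6\log L}^\infty w\,dx\le\frac12$.

**Lemma 9.** If $u_0\in\mathcal H$, then $P(u_{L^2}\in\mathcal G)\ge L^{-10}/C$. If the normalisation of $u_0$ satisfies $\int_{-3}^{L/2}w\ge\frac15$, then $P(u_{L^2}\in\mathcal G)\ge1-CL^{-11}$.

*Proof.* Normalise $u_0$. Since $\int_{-\infty}^{-3}w_0\le\frac1{10}$, one of the following cases holds.

1. $\int_{-3}^{L/2}w_0\ge\frac15$. Put $b=3L/4$ and $\lambda=e^{\ell/4}$.
2. $\int_{L/2}^{L+6\log L}w_0\ge\frac15$. Put $b=L+7\log L$ and $\lambda=L^{-9}$.

In both cases $\lambda e^{\gamma b}/N\le L^{-2}$.

Let $\sigma=\inf\{t:A_t\ge L^{11}\}$. Lemma 7 gives $P(\sigma\le L^2)\le CL^{-11}$. Put $D=14\log L$, and let $\chi(t,x)$ be the indicator of $\{t\le1\text{ or }x\le D\}$. Before time $\sigma$, Lemma 7 gives
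$$uw\le(\chi+L^{-2})w+\Xi.$$

Let $g$ solve $\partial_tg+g''=\chi g$ on $x<b$, with $g=0$ on $x\ge b$ and $g_{L^2}=\mathbf 1_J$. The Feynman–Kac formula gives $0\le g\le1$ and two lower bounds.

- On $[D+1,b-1]$ we have $g_0\ge1/(CL)$. For this, keep the Brownian path in $(D,b)$.
- On $[-3,D+1]$ we have $g_0\ge e^{-CD}/(CL)\ge L^{-C}$. For this, first move the path to $[D+1,D+2]$ in time $D$.

Put $\Theta_t=\lambda\langle w_t,g_t\rangle$. Before $\sigma$, its drift is at least $(k^2-L^{-2})\Theta_t-\lambda\|\Xi_t\|_1$. Its quadratic variation grows at rate at most $L^{-2}\Theta_t$. Since $k^2\ge\frac32L^{-2}$, Itô's formula gives
$$E\big[1-e^{-\Theta_{\sigma\wedge L^2}}\big]\ge1-e^{-\Theta_0}-\lambda L^2N^{-1/2}.$$
As $\lambda e^{-\ell/2}$ is negligible, this implies
$$P\Big(\sigma>L^2,\ \int_Jw_{L^2}\ge e^{-\ell/2}\Big)\ge1-e^{-\Theta_0}-CL^{-11}.$$
On this event $u_{L^2}\in\mathcal G$, by (8). Finally, $\Theta_0\ge e^{\ell/4}L^{-C}$ in case 1, and $\Theta_0\ge L^{-10}/C$ in case 2. ∎

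For a nonnegative function $h(s)$, write $\operatorname{Av}h=\limsup_{t\to\infty}t^{-1}\int_0^th(s)\,ds$.

**Proposition 10.** For every $u_0\in\mathcal C$, $\operatorname{Av}P(u_s\notin\mathcal G)\le CL^{-4}$.

*Proof.* We first prove this with $\mathcal H$ in place of $\mathcal G$. Define the translation-invariant quantity
$$K(u)=\frac1{NA(u)^2}\int e^{\gamma x}w(1-u)\,dx,\qquad K_t=K(u_t).$$
By (3),
$$d\log A_t=\beta_t\,dt-\tfrac12K_t\,dt+dM'_t,\qquad|\beta_t|\le1,\qquad d\langle M'\rangle_t=K_t\,dt. \tag{16}$$

By (5), $Z_y\le CLe^{-\gamma y}A$, so $\gamma F(u)\le\log A(u)+C_N$ for a constant $C_N$. For stopping times $\sigma\le t$, (7) therefore gives
$$E\log A_\sigma\ge\gamma F(u_0)-3t-C_N.$$
Stop (16) when $\int K_s\,ds$ reaches $j$, take expectations, and let $j\to\infty$. We obtain $\operatorname{Av}EK_s\le8$.

Put $h=L^{-4}$. Given $s$, normalise $u_s$ and apply Lemma 7 to the process restarted at time $s$. Consider the three conditions
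$$K_{s+h}\le L^4,\qquad|\log(A_{s+h}/A_s)|\le1,\qquad\|\Xi_h\|_1\le1/L.$$
By (16) and Chebyshev's inequality, the second fails with probability at most $CE\int_s^{s+h}K_r\,dr$. Using Markov's inequality for the other two, the time-averaged probability that any condition fails is at most $CL^{-4}$.

When all three hold, with $x_1=L+5\log L$,
$$\int_{x_1}^\infty w_{s+h}=\int_{x_1}^\infty(1-u)w+\int_{x_1}^\infty uw\le CNL^4e^{-\gamma x_1}+Ch^{-1/2}e^{-\gamma x_1}+\frac1L\le\frac CL.$$
Renormalising shifts space by at most $2$, so $u_{s+h}\in\mathcal H$. Hence $\operatorname{Av}P(u_s\notin\mathcal H)\le CL^{-4}$.

Now combine Lemma 9 with Proposition 6(a) at the times $T$ and $T-L^2$. For a negligible $\varepsilon$,
$$P(u_{s+T}\in\mathcal G)\ge P(u_s\in\mathcal G)-\varepsilon+C^{-1}L^{-10}P(u_s\in\mathcal H\setminus\mathcal G).$$
When we average over $s$, the first two probabilities cancel in the limit. Thus $\operatorname{Av}P(u_s\in\mathcal H\setminus\mathcal G)\le CL^{10}\varepsilon$, which is negligible. ∎

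## 6. Proofs of the theorems

**Proof of Theorem 1.** Apply Proposition 6(b) with $f(y)=y$. The Markov property and the bound $|B|\le3$ give, for $s\ge T$,
$$|EB(u_s)-\kappa(y_*+\gamma_E)|\le C\ell^6L^{-4}+4P(u_{s-T}\notin\mathcal G).$$
Average over $s$. By Lemma 4 and Proposition 10,
$$v_N=c+\kappa(y_*+\gamma_E)+O(\ell^6L^{-4}).$$
Substituting the values of $c$, $\kappa$, $y_*$ and $\ell$ gives the theorem. ∎

**Proof of Theorem 2.** We first show that
$$P(u_t\notin\mathcal G)\le CL^{-4}\qquad\text{for }L^{5/2}\le t\le L^4. \tag{17}$$
In the stationary case this follows from Proposition 10 and the reverse Fatou lemma, since $\mathcal G$ is translation invariant. A fixed $u_0$ satisfies the second hypothesis of Lemma 9 for large $N$. Moreover, $t-L^2$ is a sum of at most $L^2$ numbers from $[T-L^2,T]$. Iterating Proposition 6(a) proves (17).

Apply Proposition 6 on $[t-T,t]$, and call the resulting shift $m_t$. For $t=sL^3$, part (c) gives $X(u_t)-m_t\to0$ in probability, and assertion (a) follows.

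For (b), fix $\theta\in\mathbb R$ and take $f(y)=e^{i\theta y}$. Constants may now depend on $\theta$. The Gumbel law satisfies
$$\hat\nu:=\int e^{i\theta y}\,\nu(dy)=e^{i\theta y_*}\Gamma(1-i\theta),\qquad\int ye^{i\theta y}\,\nu(dy)=\big(y_*-\psi(1-i\theta)\big)\hat\nu.$$
The modulus of $\hat\nu$ is nonzero and independent of $N$. Put
$$\lambda=i\theta\kappa\big(y_*-\psi(1-i\theta)\big).$$
Proposition 6(b) and (17) give, uniformly for $t\in[s_0L^3,s_jL^3]$,
$$E|B_f(u_t)-\lambda F_f(u_t)|\le C\ell^6L^{-4},\qquad E\big|F_f(u_t)-\hat\nu e^{i\theta X(u_t)}\big|\to0.$$

By (7), $F_f(u_t)-\int_0^tB_f(u_s)\,ds$ is a martingale. Also $L^3\operatorname{Re}\lambda$ is bounded. Apply the product rule to $e^{-\lambda t}F_f(u_t)$. For $t<t'$ in the above range, we obtain
$$E\Big|E\big[e^{i\theta(X(u_{t'})-X(u_t))}\bigm|\mathcal F_t\big]-e^{\lambda(t'-t)}\Big|\to0.$$
By Theorem 1,
$$L^3\big(\lambda-i\theta(v_N-c)\big)\to-2\pi^2i\theta\big(\psi(1-i\theta)+\gamma_E\big).$$
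Successive conditioning shows that the joint characteristic function of the centred increments converges to that of the increments of $\mathcal X$. Returning to the original frame proves (b). ∎

## References

1. S. Athreya, J. Swart, Branching-coalescing particle systems, *Probab. Theory Related Fields* 131 (2005).
2. J. Bérard, J.-B. Gouéré, Brunet–Derrida behavior of branching-selection particle systems on the line, *Comm. Math. Phys.* 298 (2010).
3. J. Berestycki, N. Berestycki, J. Schweinsberg, The genealogy of branching Brownian motion with absorption, *Ann. Probab.* 41 (2013).
4. É. Brunet, B. Derrida, Shift in the velocity of a front due to a cutoff, *Phys. Rev. E* 56 (1997).
5. É. Brunet, B. Derrida, A. H. Mueller, S. Munier, Phenomenological theory giving the full statistics of the position of fluctuating pulled fronts, *Phys. Rev. E* 73 (2006), 056126.
6. J. Conlon, C. Doering, On travelling waves for the stochastic Fisher–Kolmogorov–Petrovsky–Piscunov equation, *J. Stat. Phys.* 120 (2005).
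7. A. Etheridge, R. Forien, T. Hughes, S. Penington, Fluctuations for fully pushed stochastic fronts, arXiv:2604.00128 (2026).
8. G. Ferré, G. Stoltz, Error estimates on ergodic properties of discretized Feynman–Kac semigroups, arXiv:1712.04013 (2017).
9. O. Hallatschek, The noisy edge of traveling waves, *Proc. Natl. Acad. Sci. USA* 108 (2011).
10. S. Lalley, T. Sellke, A conditional limit theorem for the frontier of a branching Brownian motion, *Ann. Probab.* 15 (1987).
11. P. Maillard, Speed and fluctuations of $N$-particle branching Brownian motion with spatial selection, *Probab. Theory Related Fields* 166 (2016); arXiv:1304.0562.
12. C. Mueller, L. Mytnik, J. Quastel, Effect of noise on front propagation in reaction-diffusion equations of KPP type, *Invent. Math.* 184 (2011); arXiv:0902.3423.
13. C. Mueller, L. Mytnik, L. Ryzhik, The speed of a random front for stochastic reaction-diffusion equations with strong noise, *Comm. Math. Phys.* 384 (2021); arXiv:1903.03645.
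14. C. Mueller, R. Sowers, Random travelling waves for the KPP equation with noise, *J. Funct. Anal.* 128 (1995).
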